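\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PF}{\mathrm{PF}_{p}}
\newcommand{\PM}{\mathrm{PM}_{p}}
\newcommand{\CV}{\mathrm{CV}_{p}}
\begin{document}
\allowdisplaybreaks
\title{Groups with isomorphic convolution algebras on $l^{p}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Fix $1<p<\infty$ with $p\neq 2$. We prove that every bounded group of invertible convolution operators on $l^{p}(H)$, where $H$ is a discrete group, has a nonzero orbit that is totally bounded modulo translations. From this we deduce that a group $G$ with infinite conjugacy classes is determined, among all discrete groups, by any one of the Banach algebras $\PF(G)$, $\PM(G)$ and $\CV(G)$, with no restriction on the norm of the isomorphism. For an arbitrary discrete group $G$, the algebra $\PF(G)$ determines the largest quotient of $G$ with infinite conjugacy classes.
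\end{abstract}
\maketitle

\section{Introduction}
Given a discrete group $G$ and $1<p<\infty$, write $\lambda_{g}$ for left translation by $g\in G$ on $l^{p}(G)$. The algebra $\PF(G)$ of {\it pseudofunctions} is the norm closed span of these operators. The algebra $\PM(G)$ of {\it pseudomeasures} is their weak$^{*}$ closed span. The algebra $\CV(G)$ of {\it convolvers} consists of all bounded operators on $l^{p}(G)$ that commute with right translations. For $p=2$, the first is the reduced group $C^{*}$-algebra and the other two are the group von Neumann algebra. By an {\it isomorphism} of Banach algebras we mean a bounded multiplicative linear bijection. A group is {\it ICC} if every element other than the identity has an infinite conjugacy class. We count the trivial group as ICC.

The isomorphism problem for these algebras asks when they determine the group. For $p=2$ they often do not: by Connes' theorem \cite{Connes}, all countably infinite amenable ICC groups have the same von Neumann algebra. For $p\neq 2$, Gardella and Thiel \cite{GT} proved that each of the three algebras, taken up to {\it isometric} isomorphism, determines the group. This extends Wendel's theorem \cite{Wendel} on $L^{1}$ group algebras, of which Kalton and Wood \cite{KW} gave a version for isomorphisms of small norm. Related results on isometric and contractive maps between groupoid algebras appear in \cite{CGT} and \cite{GG}. These results leave open the problem for isomorphisms of arbitrary norm. To our knowledge, it was not known even whether $\CV(\mathbb{F}_{2})$ and $\CV(\mathbb{F}_{3})$ are isomorphic, where $\mathbb{F}_{n}$ is the free group of rank $n$.

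Some hypothesis on the group is needed, because two finite abelian groups of the same order have isomorphic algebras. We solve the problem whenever the algebra has trivial center, that is, for all ICC groups. If $p\neq 2$ and $G$ is ICC, then each of the three algebras determines $G$ among all discrete groups. Moreover, on the operators $\lambda_{g}$, every isomorphism is given by a group isomorphism, a character and a similarity (Corollary \ref{icc}). For an arbitrary discrete group $G$, we prove that $\PF(G)$ determines the largest ICC quotient of $G$ (Corollary \ref{general}). Both results come from a compactness property of bounded groups of convolvers (Theorem \ref{main}).

The argument in \cite{GT} recovers the group from the invertible isometries in the algebra by means of Lamperti's theorem \cite{Lamperti}, and a general isomorphism does not preserve isometries. We follow instead the method by which Boedihardjo \cite{Boedihardjo} proved that bounded representations of $C^{*}$-algebras on $l^{p}$ have compact orbits. There, a comparison of $l^{p}$ with $l^{2}$ controls weakly null sequences, uniform convexity at an almost maximal point of an orbit gives norm convergence, and the resulting compactness gives finite dimensional representations. Orbits of groups of convolvers are usually not compact, as the regular representation shows, so we carry out these steps modulo translations.

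Several other ideas are borrowed. Ioana, Popa and Vaes \cite[Theorem 3.1]{IPV} showed that a uniform lower bound on the largest Fourier coefficient can force one group of unitaries to be conjugate to another in a group von Neumann algebra; see also \cite{KV}. Theorem \ref{main}(ii) is modeled on their result, although we do not use it. The averaging in Lemma \ref{generic} is in the spirit of Popa's intertwining technique \cite{Popa}. Taking weak limits after translation is the basic device of concentration compactness \cite{Lions}, and minimal idempotent ultrafilters are a standard way to detect compact orbits in ergodic theory \cite{Bergelson}.

\section{Main results and proofs}
In what follows, scalars are complex; groups are discrete, with identity $e$; $\mathbb{T}$ is the unit circle; $\delta_{t}$ is the point mass at $t$; $p\in(1,\infty)\backslash\{2\}$ is fixed; $q$ is its conjugate exponent; and $r=\min(p,q)$, so that $r<2$. A {\it bounded representation} $\phi\colon G\to\CV(H)$ is a homomorphism from a group $G$ into the invertible elements of $\CV(H)$ with $\sup_{g}\|\phi(g)\|<\infty$.

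We write $R(G)$ for the smallest normal subgroup of $G$ with ICC quotient. It is obtained by factoring out the elements with finite conjugacy class and repeating this transfinitely. It is amenable, since groups with finite conjugacy classes are amenable and amenability passes to extensions and increasing unions.

\begin{theorem}\label{main}
Suppose that $G$ and $H$ are groups and that $\phi\colon G\to\CV(H)$ is a bounded representation.
\begin{enumerate}[(i)]
\item There is a nonzero $\xi\in l^{p}(H)$ with the following property. For every $\epsilon>0$, there is a finite set $E\subset l^{p}(H)$ such that each $\phi(g)\xi$ is within distance $\epsilon$ of a right translate of a member of $E$.
\item Assume that one of the following holds:
\begin{enumerate}[(A)]
\item $H$ is ICC and $\phi(G)$ spans a dense subspace of $\PF(H)$;
\item $\phi(G)\subset\mathcal{B}$, where $\mathcal{B}$ is $\PM(H)$ or $\CV(H)$, and every finite dimensional subspace of $\mathcal{B}$ invariant under conjugation by $\phi(G)$ is contained in $\mathbb{C}1$.
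\end{enumerate}
Then there are homomorphisms $\theta\colon G\to H$ and $\chi\colon G\to\mathbb{T}$ and an invertible $w\in\CV(H)$ such that
\[\phi(g)=\chi(g)\,w\lambda_{\theta(g)}w^{-1},\quad g\in G.\]
In case (A), $\theta$ is onto and $w,w^{-1}\in\PM(H)$. In case (B), $w,w^{-1}\in\mathcal{B}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{icc}
Let $\mathcal{A}$ stand for one of $\PF$, $\PM$ and $\CV$. If $G$ is an ICC group and $H$ is any group, then $\mathcal{A}(G)$ and $\mathcal{A}(H)$ are isomorphic if and only if $G$ and $H$ are isomorphic. For every isomorphism $\Phi\colon\mathcal{A}(G)\to\mathcal{A}(H)$, there are a group isomorphism $\theta\colon G\to H$, a homomorphism $\chi\colon G\to\mathbb{T}$ and an invertible $w\in\CV(H)$ such that
\[\Phi(\lambda_{g})=\chi(g)\,w\lambda_{\theta(g)}w^{-1},\quad g\in G.\]
\end{corollary}

\begin{corollary}\label{general}
If $G$ and $H$ are any groups for which $\PF(G)$ and $\PF(H)$ are isomorphic, then $G/R(G)$ and $H/R(H)$ are isomorphic.
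\end{corollary}

For instance, the algebras $\CV(\mathbb{F}_{n})$, for $n\geq 2$, are pairwise nonisomorphic. The wreath products $\mathbb{Z}_{4}\wr\mathbb{Z}$ and $(\mathbb{Z}_{2}\times\mathbb{Z}_{2})\wr\mathbb{Z}$ have the same reduced $C^{*}$-algebra, namely the crossed product of the full shift on four symbols, but their algebras $\PF$ are not isomorphic.

When $\|\phi(g)\|\leq 1$ for all $g$, Theorem \ref{main} is immediate. Each $\phi(g)$ is then a surjective isometry, so $\phi(g)\delta_{e}$ is a multiple of a point mass \cite{Lamperti}, and one can take $\xi=\delta_{e}$ and $w=1$. Our proof of the general case relies on reflexivity and uniform convexity, so it does not cover $p=1$. Weak$^{*}$ continuity of $\Phi$ is neither assumed nor asserted in Corollary \ref{icc}.

Here is the plan. We take weak limits of pairs $(\phi(g)\lambda_{h}^{-1},\lambda_{h}\phi(g)^{-1})$ along an ultrafilter on $G$, with $h\in H$ depending on $g$. Lemma \ref{limits} uses $p\neq 2$ to find a limit $(a,b)$ for which $ab$ has nonzero trace. If the ultrafilter is idempotent, such a pair returns to itself weakly modulo translations. Uniform convexity (Lemma \ref{weaknorm}) then makes it return in norm (Lemma \ref{recurrent}), and Theorem \ref{main}(i) follows. For Theorem \ref{main}(ii), averaging over the orbit shows that conjugation by the translations involved sends every nontrivial element of $H$ to infinity (Lemma \ref{generic}). If $b\phi(f)a$ had two nonzero coefficients, these translations would pull them apart, which compactness forbids (Lemma \ref{onepoint}).

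We first record some elementary estimates. For $x\in\CV(H)$ and $t\in H$, put $x(t)=(x\delta_{e})(t)$. Then $(x\delta_{s})(t)=x(ts^{-1})$, so this function determines $x$, and
\[(xy)(t)=\sum_{s\in H}x(ts^{-1})y(s),\qquad(\lambda_{s}x\lambda_{u})(t)=x(s^{-1}tu^{-1}).\]
We keep $\|x\|$ for the operator norm and write $\|x\|_{p}$, $\|x\|_{2}$, and so on, for the norms of the function. Every column of $x$ has norm $\|x\|_{p}$ and every row, as a functional on $l^{p}(H)$, has norm $\|x\|_{q}$. Hence
\begin{equation}\label{rowcol}
\|x\|_{r}\leq\|x\|,\qquad\|xy\|_{p}\leq\|x\|\|y\|_{p},\qquad\|xy\|_{q}\leq\|x\|_{q}\|y\|.
\end{equation}
Since $r<2$, we also have
\begin{equation}\label{ltwo}
\|x\|_{2}\leq\|x\|_{\infty}^{1-\frac{r}{2}}\|x\|^{\frac{r}{2}}\leq\|x\|,\qquad\|xy\|_{\infty}\leq\|x\|_{2}\|y\|_{2}.
\end{equation}
The functional $\tau(x)=x(e)$ satisfies $\tau(xy)=\sum_{t}x(t)y(t^{-1})=\tau(yx)$.

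On bounded subsets of $\CV(H)$, pointwise convergence of these functions agrees with weak operator convergence and with weak$^{*}$ convergence. In this topology, multiplication is separately continuous and the closed balls of $\PM(H)$ and $\CV(H)$ are compact.

Until Theorem \ref{main} is proved, fix a bounded representation $\phi\colon G\to\CV(H)$ and put $K=\sup_{g}\|\phi(g)\|$. The group $G\times H$ acts linearly on pairs of convolvers by
\[(g,h)\cdot(x,y)=\big(\phi(g)x\lambda_{h}^{-1},\ \lambda_{h}y\phi(g)^{-1}\big).\]
This action preserves the norm
\[|(x,y)|=\sup_{f\in G}\|\phi(f)x\|_{p}+\sup_{f\in G}\|y\phi(f)\|_{q}.\]
Our first lemma adapts the uniform convexity argument of \cite[Lemma 2.9]{Boedihardjo}.

\begin{lemma}\label{weaknorm}
Suppose that $z$ is a pair of convolvers and that a net $z_{\alpha}=(g_{\alpha},h_{\alpha})\cdot z$ converges to $z$ pointwise in both coordinates. Then $|z_{\alpha}-z|\to 0$.
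\end{lemma}
\begin{proof}
Write $z=(x,y)$ and $z_{\alpha}=(x_{\alpha},y_{\alpha})$. We treat the first coordinate, and may assume that $m=\sup_{f}\|\phi(f)x\|_{p}$ is positive. Let $\epsilon>0$. Since $l^{p}(H)$ is uniformly convex \cite{Clarkson}, there is $\gamma>0$ such that any two vectors of norm at most $m$ whose sum has norm greater than $(2-\gamma)m$ are at distance less than $\epsilon m$.

Choose $f\in G$ with $2\|\phi(f)x\|_{p}>(2-\gamma)m$. We have
\[\|\phi(f)x_{\alpha}\|_{p}=\|\phi(fg_{\alpha})x\|_{p}\leq m,\]
and $\phi(f)x_{\alpha}\to\phi(f)x$ pointwise. Therefore
\[\liminf_{\alpha}\|\phi(f)x_{\alpha}+\phi(f)x\|_{p}\geq 2\|\phi(f)x\|_{p}>(2-\gamma)m.\]
So eventually $\|\phi(f)(x_{\alpha}-x)\|_{p}<\epsilon m$, and then (\ref{rowcol}) gives
\[\sup_{f'\in G}\|\phi(f')(x_{\alpha}-x)\|_{p}\leq K\epsilon m.\]
The second coordinate is handled in the same way, with $l^{q}(H)$ in place of $l^{p}(H)$ and with $\phi(f)$ multiplying on the right.
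\end{proof}

To produce a pair to which Lemma \ref{weaknorm} applies, we need a suitable ultrafilter.

\begin{lemma}[\cite{HS}, Corollary 2.6 and Theorem 4.39]\label{ultra}
Every group $G$ carries an ultrafilter $\mathcal{U}$ such that
\begin{enumerate}[(i)]
\item a set $S\subset G$ belongs to $\mathcal{U}$ if and only if $S^{\star}=\{f\in G\colon f^{-1}S\in\mathcal{U}\}$ belongs to $\mathcal{U}$; and
\item for every $S\in\mathcal{U}$, there is a finite set $F\subset G$ with $G=FS^{\star}$.
\end{enumerate}
\end{lemma}

Any minimal idempotent of $\beta G$ has these properties. Fix such an ultrafilter. From now on, ``almost all'' and $\lim_{g}$ refer to $\mathcal{U}$. A map on $G$ that almost always takes values in a given finite set is almost always constant. Property (i) says that a statement holds for almost all $g$ if and only if, for almost all $f$, it holds at $fg$ for almost all $g$. In particular,
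\begin{equation}\label{iterated}
\lim_{g}v(g)=\lim_{f}\lim_{g}v(fg)
\end{equation}
for every bounded function $v$ on $G$. If $S\in\mathcal{U}$ and $f\in S^{\star}$, then $f^{-1}S$ meets $S$. So property (ii) gives $G=FSS^{-1}$.

For a map $h\colon G\to H$, define the pointwise limit
\[z_{h}=(a_{h},b_{h})=\lim_{g}\,(g,h(g))\cdot(1,1).\]
Thus $\|a_{h}\|,\|b_{h}\|\leq K$ and
\begin{equation}\label{coefficients}
a_{h}(t)=\lim_{g}\phi(g)\big(th(g)\big),\qquad b_{h}(t^{-1})=\lim_{g}\phi(g^{-1})\big((th(g))^{-1}\big).
\end{equation}
Call two maps $h$ and $h'$ {\it equivalent} if there is $c\in H$ with $h'(g)=ch(g)$ for almost all $g$. In that case $z_{h'}=(e,c)\cdot z_{h}$.

\begin{lemma}\label{limits}
The pairs $z_{h}$ have the following properties.
\begin{enumerate}[(i)]
\item If $h_{1},\ldots,h_{n}$ are pairwise inequivalent, then $\sum_{i}\|a_{h_{i}}\|_{p}^{p}\leq K^{p}$.
\item There is a map $h\colon G\to H$ with $\tau(a_{h}b_{h})\neq 0$.
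\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $F\subset H$ be finite. By inequivalence, the sets $Fh_{1}(g),\ldots,Fh_{n}(g)$ are pairwise disjoint for almost all $g$. So (\ref{coefficients}) gives
\[\sum_{i=1}^{n}\sum_{t\in F}|a_{h_{i}}(t)|^{p}\leq\lim_{g}\|\phi(g)\|_{p}^{p}\leq K^{p}.\]
Take the supremum over $F$.

(ii) Put $\mu_{g}(s)=\phi(g)(s)\,\phi(g^{-1})(s^{-1})$ for $s\in H$. By the Cauchy--Schwarz inequality and (\ref{rowcol}),
\[\sum_{s\in H}|\mu_{g}(s)|^{\frac{r}{2}}\leq K^{r},\qquad\text{while}\qquad\sum_{s\in H}\mu_{g}(s)=\tau(\phi(g)\phi(g^{-1}))=1.\]
Choose distinct elements $s_{1}(g),s_{2}(g),\ldots$ of $H$ that exhaust the support of $\mu_{g}$ and along which $|\mu_{g}|$ is nonincreasing. If $H$ is finite, this is an enumeration of $H$. Then
\begin{equation}\label{decay}
|\mu_{g}(s_{n}(g))|\leq K^{2}n^{-\frac{2}{r}}.
\end{equation}
The right side is summable because $r<2$. Hence the numbers $\alpha_{n}=\lim_{g}\mu_{g}(s_{n}(g))$ are absolutely summable and $\sum_{n}\alpha_{n}=1$.

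Partition $\{n\colon\alpha_{n}\neq 0\}$ according to the equivalence class of the map $s_{n}$. For some part $I$, we have $\sum_{n\in I}\alpha_{n}\neq 0$. Let $h$ be one of the maps $s_{n}$ with $n\in I$. For each $n\in I$, there is a unique $t_{n}\in H$ with $s_{n}(g)=t_{n}h(g)$ for almost all $g$, and the elements $t_{n}$ are distinct. Conversely, suppose that $\lim_{g}\mu_{g}(th(g))\neq 0$. By (\ref{decay}), for almost all $g$ we have $th(g)=s_{n}(g)$ with $n$ in a fixed finite set, and hence with $n$ fixed. Then $n\in I$ and $t=t_{n}$. It follows from (\ref{coefficients}) that
\[\tau(a_{h}b_{h})=\sum_{t\in H}\lim_{g}\mu_{g}(th(g))=\sum_{n\in I}\alpha_{n}\neq 0.\qedhere\]
\end{proof}

\begin{lemma}\label{recurrent}
There are a pair $z=(a,b)$ of convolvers of norm at most $K$ and a map $k\colon G\to H$ such that $\tau(ab)\neq 0$ and
\[\lim_{g}|(g,k(g))\cdot z-z|=0.\]
If $\phi(G)\subset\PM(H)$, then $a,b\in\PM(H)$.
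\end{lemma}
\begin{proof}
For any map $h\colon G\to H$ and $f\in G$, write $h_{f}(g)=h(fg)$. By (\ref{iterated}) and separate continuity of multiplication,
\begin{equation}\label{parent}
z_{h}=\lim_{f}\,(f,e)\cdot z_{h_{f}}\quad\text{pointwise}.
\end{equation}

Take $h$ from Lemma \ref{limits}(ii), so that $a_{h}\neq 0$. By (\ref{parent}), for almost all $f$,
\[K\|a_{h_{f}}\|_{p}\geq\|\phi(f)a_{h_{f}}\|_{p}>\tfrac{1}{2}\|a_{h}\|_{p}.\]
By Lemma \ref{limits}(i), the maps $h_{f}$ satisfying this inequality lie in finitely many equivalence classes. So almost all of them are equivalent to a single map $j$. That is, there is a map $c\colon G\to H$ such that, for almost all $f$,
\begin{equation}\label{split}
h(fg)=c(f)j(g)\quad\text{for almost all }g.
\end{equation}

Apply Lemma \ref{ultra}(i) to (\ref{split}), once in the variable $g$ and once in the variable $f$. We find that for almost all $f'$, for almost all $f$, for almost all $g$,
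\[c(f')j(fg)=h(f'fg)=c(f'f)j(g).\]
Fix one such $f'$ and put $k(f)=c(f')^{-1}c(f'f)$. Then $z_{j_{f}}=(e,k(f))\cdot z_{j}$ for almost all $f$. Let $z=(a,b)=z_{j}$. Formula (\ref{parent}) for the map $j$ says that $(f,k(f))\cdot z\to z$ pointwise along $\mathcal{U}$. By Lemma \ref{weaknorm}, the convergence holds in the norm $|\cdot|$.

It remains to check the trace. By (\ref{parent}), (\ref{split}) and the norm convergence just proved,
\[z_{h}=\lim_{f}\,(f,c(f))\cdot z=\lim_{f}\,(e,c(f)k(f)^{-1})\cdot z\quad\text{pointwise}.\]
If $c(f)k(f)^{-1}$ were not almost always constant, it would almost always lie outside any given finite set. Since the function $a$ vanishes at infinity, we would get $a_{h}=0$. Hence $z_{h}=(e,c_{0})\cdot z$ for some $c_{0}\in H$, and so $ab=a_{h}b_{h}$ has nonzero trace.

The last assertion holds because $a$ and $b$ are weak$^{*}$ limits of the operators $\phi(g)\lambda_{j(g)}^{-1}$ and $\lambda_{j(g)}\phi(g^{-1})$.
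\end{proof}

Fix $z=(a,b)$ and $k$ as in Lemma \ref{recurrent}. Both coordinates of any pair in the $G\times H$ orbit of $z$ have operator norm at most $K^{2}$. So by (\ref{ltwo}), any two pairs $(x,y)$ and $(x',y')$ in this orbit satisfy
\begin{equation}\label{modulus}
\max(\|x-x'\|_{2},\|y-y'\|_{2})\leq(2K^{2})^{\frac{r}{2}}\,|(x,y)-(x',y')|^{1-\frac{r}{2}}.
\end{equation}
For a subgroup $L$ of $H$, put
\[d_{L}(g,g')=\inf_{l\in L}|(g,l)\cdot z-(g',e)\cdot z|.\]
Since $G\times H$ acts isometrically, $d_{L}$ is a left invariant pseudometric on $G$.

\begin{lemma}\label{totally}
Suppose that $L$ is a subgroup of $H$ and that there is $S_{0}\in\mathcal{U}$ with $k(s)k(s')^{-1}\in L$ for all $s,s'\in S_{0}$. Then $(G,d_{L})$ is totally bounded.
\end{lemma}
\begin{proof}
Given $\epsilon>0$, the set
\[S=\{s\in S_{0}\colon|(s,k(s))\cdot z-z|<\tfrac{\epsilon}{2}\}\]
belongs to $\mathcal{U}$. So $G=FSS^{-1}$ for some finite set $F$. Write $g\in G$ as $fs(s')^{-1}$ with $f\in F$ and $s,s'\in S$, and put $l=k(s)k(s')^{-1}\in L$. Then
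\[(g,l)=(f,e)\,(s,k(s))\,(s',k(s'))^{-1}.\]
Each of the last two factors moves $z$ by less than $\frac{\epsilon}{2}$. Hence $d_{L}(g,f)<\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Take $\xi=a\delta_{e}$, which is nonzero because $\tau(ab)\neq 0$. By Lemma \ref{totally} with $L=H$, there is a finite set $F\subset G$ such that every $g\in G$ satisfies $\|\phi(g)a-\phi(f)a\lambda_{l}\|_{p}<\epsilon$ for some $f\in F$ and $l\in H$. The set $E=\{\phi(f)\xi\colon f\in F\}$ is as required.
\end{proof}

For the second part of the theorem, we average over $G$. Recall that a bounded function on $G$ is {\it almost periodic} if its left translates form a totally bounded subset of $l^{\infty}(G)$. By the Arzel\`a--Ascoli theorem, this holds for every bounded function that is uniformly continuous for a totally bounded left invariant pseudometric.

\begin{lemma}[\cite{vN}]\label{mean}
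The almost periodic functions on a group $G$ form a unital $C^{*}$-subalgebra of $l^{\infty}(G)$ that contains the coefficients of all finite dimensional unitary representations. This algebra has a translation invariant state $M$. If $v$ is almost periodic and $M(uv)=0$ for every such coefficient $u$, then $v=0$.
\end{lemma}

We also need Kaplansky's direct finiteness theorem for convolvers. The proof is the usual one for group rings (see \cite[Chapter 2]{Passman}), arranged so that boundedness on $l^{2}(H)$ is not required.

\begin{lemma}\label{finite}
If $x,y\in\CV(H)$ and $xy=1$, then $yx=1$.
\end{lemma}
\begin{proof}
The element $v=1-yx$ is an idempotent with $\tau(v)=0$. Let $P$ be the orthogonal projection of $l^{2}(H)$ onto the closed span of the right translates of the function $v$, and let $u=P\delta_{e}$. Since $P$ commutes with right translations, it is left convolution by $u$. So $u*v=v$. Left convolution by $v$ is continuous from $l^{2}(H)$ to $l^{\infty}(H)$ and fixes every right translate of $v$. So $v*u=u$. Therefore
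\[0=v(e)=(u*v)(e)=(v*u)(e)=u(e)=\|u\|_{2}^{2}.\]
Hence $u=0$ and $v=u*v=0$.
\end{proof}

\begin{lemma}\label{generic}
Assume (A) or (B) of Theorem \ref{main}. If $c\in H\backslash\{e\}$ and $F\subset H$ is finite, then $k(g)ck(g)^{-1}\notin F$ for almost all $g$.
\end{lemma}
\begin{proof}
Otherwise there are $c'\neq e$ and $S_{0}\in\mathcal{U}$ such that $k(s)ck(s)^{-1}=c'$ for all $s\in S_{0}$. Let $L$ be the centralizer of $c'$ in $H$. Then $k(s)k(s')^{-1}\in L$ for $s,s'\in S_{0}$, so $d_{L}$ is totally bounded by Lemma \ref{totally}.

Let $P$ be one of three operators on $l^{p}(H)$: the identity, $\lambda_{c'}$, or the coordinate projection onto $l^{p}(L)$. Put
\[P_{g}=\phi(g)aPb\phi(g)^{-1},\quad g\in G.\]
These operators are uniformly bounded and $\phi(f)P_{g}\phi(f)^{-1}=P_{fg}$. Since $P$ commutes with $\lambda_{l}$ for $l\in L$, we have
\begin{equation}\label{representative}
P_{g}=xPy\quad\text{whenever }(x,y)=(g,l)\cdot z\text{ and }l\in L.
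\end{equation}
Since $P$ is also a contraction on $l^{2}(H)$, each matrix entry of $xPy$, for any $x,y\in\CV(H)$, has modulus at most $\|x\|_{2}\|y\|_{2}$. By (\ref{modulus}) and (\ref{representative}), the matrix entries of $P_{g}$ are uniformly continuous in $g$ for $d_{L}$, and so are almost periodic. By approximation, so is $g\mapsto\langle P_{g}\zeta,\zeta^{*}\rangle$ for all $\zeta\in l^{p}(H)$ and $\zeta^{*}\in l^{q}(H)$. For almost periodic $u$, we can therefore define a bounded operator $T_{u}$ on $l^{p}(H)$ by
\[\langle T_{u}\zeta,\zeta^{*}\rangle=M\big(g\mapsto u(g)\langle P_{g}\zeta,\zeta^{*}\rangle\big).\]
Invariance of $M$ gives
\begin{equation}\label{covariance}
\phi(f)T_{u}\phi(f)^{-1}=T_{u(f^{-1}\,\cdot\,)},\quad f\in G.
\end{equation}

Case 1: (A) holds

Take $P$ to be the projection onto $l^{p}(L)$. With $(x,y)$ as in (\ref{representative}), the diagonal entry of $P_{g}$ at $t\in H$ is
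\[D_{g}(tL)=\sum_{s\in tL}x(s)y(s^{-1}).\]
Thus $D_{g}\in l^{1}(H/L)$ has norm at most $K^{4}$, and the sum of its values is $\tau(xy)=\tau(ab)$. By (\ref{modulus}) and the Cauchy--Schwarz inequality, $g\mapsto D_{g}$ is uniformly continuous from $(G,d_{L})$ to $l^{1}(H/L)$, so its range is totally bounded. Hence there is a finite set $E\subset H/L$ such that
\begin{equation}\label{tail}
\Big|\sum_{tL\in E}D_{g}(tL)-\tau(ab)\Big|\leq\tfrac{1}{2}|\tau(ab)|,\quad g\in G.
\end{equation}

By (\ref{covariance}), $T_{1}$ commutes with $\phi(G)$, and so with every $\lambda_{t}$ by (A). Its diagonal entries $M(g\mapsto D_{g}(tL))$ therefore all equal the same number $\beta$. Since $H$ is ICC, $L$ has infinite index. Summing over $n$ distinct cosets gives $n|\beta|\leq K^{4}$ for every $n$, so $\beta=0$. Applying $M$ in (\ref{tail}) now gives $|\tau(ab)|\leq\frac{1}{2}|\tau(ab)|$. This is impossible since $\tau(ab)\neq 0$.

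Case 2: (B) holds

Take $P$ to be $1$ or $\lambda_{c'}$. Since $a,b\in\mathcal{B}$, every $P_{g}$ lies in $\mathcal{B}$. By the Hahn--Banach theorem, $T_{u}$ lies in the weak operator closed convex hull of the bounded set $\{u(g)P_{g}\colon g\in G\}$. So $T_{u}\in\mathcal{B}$.

Let $u$ range over the span of the coefficients of one finite dimensional unitary representation of $G$. By (\ref{covariance}), the operators $T_{u}$ form a finite dimensional subspace of $\mathcal{B}$ invariant under conjugation by $\phi(G)$. By (B), they are scalars. So for $t\neq e$, we have $M(g\mapsto u(g)P_{g}(t))=0$ for every coefficient $u$, and Lemma \ref{mean} gives $P_{g}(t)=0$ for all $g$.

Taking $g=e$, we see that both $ab$ and $a\lambda_{c'}b$ are scalars. Since $\tau(ab)\neq 0$, Lemma \ref{finite} shows that $a$ is invertible and that $b$ is a nonzero multiple of $a^{-1}$. Then $\lambda_{c'}$ is a scalar, contrary to $c'\neq e$.
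\end{proof}

\begin{lemma}\label{onepoint}
Assume (A) or (B) of Theorem \ref{main}. For every $f\in G$, the convolver $b\phi(f)a$ is a scalar multiple of $\lambda_{c}$ for some $c\in H$.
\end{lemma}
\begin{proof}
Put $x=b\phi(f)a$ and suppose that $x(c_{1})$ and $x(c_{2})$ are nonzero, where $c_{1}\neq c_{2}$. Choose $t\in H$ with $a(t)\neq 0$ and let
\[\eta=\min_{i=1,2}|a(t)x(c_{i})|>0.\]
We estimate $y_{g}=\phi(g)ax$ in two ways.

By Lemma \ref{recurrent} and (\ref{modulus}), $\lim_{g}\|\phi(g)a-a\lambda_{k(g)}\|_{2}=0$. So by (\ref{ltwo}), $\lim_{g}\|y_{g}-a\lambda_{k(g)}x\|_{\infty}=0$. Now
\[(a\lambda_{k(g)}x)\big(tk(g)c_{i}\big)=\sum_{c\in H}a\big(tk(g)c_{i}c^{-1}k(g)^{-1}\big)\,x(c).\]
By Lemma \ref{generic}, each term with $c\neq c_{i}$ tends to $0$ along $\mathcal{U}$. The terms outside a finite set $F$ contribute at most $\|a\|_{2}(\sum_{c\notin F}|x(c)|^{2})^{\frac{1}{2}}$, uniformly in $g$. Hence
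\begin{equation}\label{twopeaks}
\lim_{g}y_{g}\big(tk(g)c_{i}\big)=a(t)x(c_{i}),\quad i=1,2.
\end{equation}

On the other hand, $y_{g}=v_{g}\,\phi(gf)a$, where
\[v_{g}=\phi(g)ab\phi(g)^{-1}=\big(\phi(g)a\lambda_{k(g)}^{-1}\big)\big(\lambda_{k(g)}b\phi(g)^{-1}\big).\]
The two factors on the right converge to $a$ and $b$ in $l^{2}(H)$ along $\mathcal{U}$. By (\ref{ltwo}), $v_{g}\to ab$ in $l^{\infty}(H)$, and then also in $l^{2}(H)$. By Lemma \ref{totally} with $L=H$ and (\ref{modulus}), there are $f_{0}\in G$ and a map $m\colon G\to H$ such that
\[\|\phi(gf)a-\phi(f_{0})a\lambda_{m(g)}\|_{2}<\frac{\eta}{4K^{2}}\]
for almost all $g$. Put $y=ab\phi(f_{0})a$. Since $\|ab\|_{2}\leq K^{2}$ and $\|\phi(gf)a\|_{2}\leq K^{2}$, we obtain
\begin{equation}\label{onepeak}
\|y_{g}-y\lambda_{m(g)}\|_{\infty}\leq K^{2}\|v_{g}-ab\|_{2}+\frac{\eta}{4}<\frac{\eta}{3}
\end{equation}
for almost all $g$.

The set $E=\{s\in H\colon|y(s)|>\frac{\eta}{3}\}$ is finite. By (\ref{twopeaks}) and (\ref{onepeak}), both $tk(g)c_{1}m(g)^{-1}$ and $tk(g)c_{2}m(g)^{-1}$ lie in $E$ for almost all $g$. For these $g$,
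\[k(g)c_{1}c_{2}^{-1}k(g)^{-1}\in t^{-1}EE^{-1}t.\]
This contradicts Lemma \ref{generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By Lemma \ref{onepoint} with $f=e$, the function $ba$ is supported on one point. Its value at $e$ is $\tau(ab)\neq 0$, so $ba=\tau(ab)1$. By Lemma \ref{finite}, $w=a$ is invertible, with inverse $\tau(ab)^{-1}b$. By Lemma \ref{recurrent}, $w$ and $w^{-1}$ lie in the stated algebra.

Lemma \ref{onepoint} now gives $w^{-1}\phi(g)w=\chi(g)\lambda_{\theta(g)}$ for a unique nonzero scalar $\chi(g)$ and a unique $\theta(g)\in H$. Uniqueness makes $\chi$ and $\theta$ homomorphisms. Since $\chi$ is bounded, it takes values in $\mathbb{T}$.

In case (A), let $P$ be the coordinate projection onto $l^{p}(\theta(G))$. The operator $wPw^{-1}$ commutes with $\phi(G)$, hence with $\PF(H)$, and hence with its weak$^{*}$ closure, which contains $w$. So $P=wPw^{-1}$, and $P$ commutes with every left translation. This forces $\theta(G)=H$.
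\end{proof}

\begin{proof}[Proof of Corollary \ref{icc}]
Isomorphic groups clearly have isomorphic algebras. Let $\Phi\colon\mathcal{A}(G)\to\mathcal{A}(H)$ be an isomorphism.

Suppose that $V\subset\mathcal{A}(G)$ is a finite dimensional subspace invariant under conjugation by the operators $\lambda_{g}$. Regard $V$ as a subspace of $l^{2}(G)$ and choose an orthonormal basis $v_{1},\ldots,v_{n}$. The function $\sum_{i}|v_{i}|^{2}$ does not depend on the basis, so it is constant on conjugacy classes. It is summable and $G$ is ICC, so it is supported on $\{e\}$. Thus $V\subset\mathbb{C}1$. In particular, $\mathcal{A}(G)$ has trivial center, and so does $\mathcal{A}(H)$. The sum of the operators $\lambda_{h}$ over a finite conjugacy class of $H$ is central in $\mathcal{A}(H)$. Hence $H$ is ICC.

The bounded representation $\phi(g)=\Phi(\lambda_{g})$ therefore satisfies (A) if $\mathcal{A}=\PF$, and (B) in the other two cases. By Theorem \ref{main}(ii),
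\[\Phi(\lambda_{g})=\chi(g)\,w\lambda_{\theta(g)}w^{-1}.\]
If $\theta(g)=e$, then $\Phi(\lambda_{g})$ is a scalar and so $g=e$. Thus $\theta$ is injective. For $\mathcal{A}=\PF$, it is also onto and we are done.

In the other two cases, $w$ is invertible in $\mathcal{A}(H)$. The same argument applied to $\Phi^{-1}$ gives
\[\Phi^{-1}(\lambda_{h})=\chi'(h)\,v\lambda_{\theta'(h)}v^{-1},\]
where $\theta'\colon H\to G$ is injective and $v$ is invertible in $\mathcal{A}(G)$. Put $\sigma=\theta'\circ\theta$ and $u=\Phi^{-1}(w)v$. Composing the two formulas, we get
\[\lambda_{g}u=\chi(g)\chi'(\theta(g))\,u\lambda_{\sigma(g)},\quad g\in G.\]
The set $E\subset G$ on which the function $u$ has maximal modulus is finite and nonempty, and $gE=E\sigma(g)$ for all $g$. So the finite set $EE^{-1}$ is invariant under conjugation. Since $G$ is ICC, $E$ is a single point $t$, and $\sigma(g)=t^{-1}gt$. Hence $\sigma$ is bijective. It follows that $\theta'$ is bijective, and then so is $\theta$.
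\end{proof}

The remaining corollary requires a standard fact, whose short proof we include.

\begin{lemma}\label{quotient}
For a normal subgroup $N$ of a group $G$, the map $\lambda_{g}\mapsto\lambda_{gN}$ extends to a bounded homomorphism from $\PF(G)$ to $\PF(G/N)$ if and only if $N$ is amenable.
\end{lemma}
\begin{proof}
We use Reiter's criterion: $N$ is amenable if and only if there is a net of unit vectors $\zeta_{\alpha}\in l^{p}(N)$ with $\|\lambda_{n}\zeta_{\alpha}-\zeta_{\alpha}\|_{p}\to 0$ for all $n\in N$.

Given such a net, choose a section $\sigma\colon G/N\to G$ and define isometries $J_{\alpha}\colon l^{p}(G/N)\to l^{p}(G)$ by $J_{\alpha}\delta_{s}=\lambda_{\sigma(s)}\zeta_{\alpha}$. Since $g\sigma(s)\in\sigma(gs)N$, we have $\lambda_{g}J_{\alpha}-J_{\alpha}\lambda_{gN}\to 0$ strongly. So the map in question is contractive on the span of the operators $\lambda_{g}$.

Conversely, suppose that it extends. Let $F\subset N$ be finite with $e\in F$. The operator $|F|^{-1}\sum_{n\in F}\lambda_{n}$ is mapped to $1$, so its spectrum in $\PF(G)$ contains $1$ and its norm is $1$. Decomposing $G$ into cosets shows that its norm on $l^{p}(N)$ is also $1$. By uniform convexity, a unit vector at which this norm is almost attained is almost fixed by each $\lambda_{n}$ with $n\in F$.
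\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
Let $\Phi\colon\PF(G)\to\PF(H)$ be an isomorphism. Lemma \ref{quotient} provides homomorphisms
\[\pi_{G}\colon\PF(G)\to\PF(G/R(G)),\qquad\pi_{H}\colon\PF(H)\to\PF(H/R(H)),\]
both with dense range. By case (A) of Theorem \ref{main}(ii),
\[\pi_{G}\Phi^{-1}(\lambda_{h})=\chi'(h)\,v\lambda_{\theta'(h)}v^{-1},\quad h\in H,\]
where $\theta'\colon H\to G/R(G)$ is onto. Conjugation by the operator of multiplication by $\chi'$ is an automorphism of $\PF(H)$ sending $\lambda_{h}$ to $\chi'(h)\lambda_{h}$. After composing $\Phi$ with it, we may assume that $\chi'=1$.

Let $N=\ker\theta'$. The map $x\mapsto v^{-1}\pi_{G}\Phi^{-1}(x)v$ is a bounded extension of $\lambda_{h}\mapsto\lambda_{\theta'(h)}$, so $N$ is amenable by Lemma \ref{quotient}. Since $H/N$ is ICC, $N$ contains $R(H)$. Lemma \ref{quotient}, applied to the amenable subgroup $N/R(H)$ of $H/R(H)$, shows that this map factors through $\pi_{H}$. Hence
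\begin{equation}\label{kernels}
\ker\pi_{H}\subset\ker(\pi_{G}\Phi^{-1}).
\end{equation}

A second application of Theorem \ref{main}(ii) gives
\[\pi_{H}\Phi(\lambda_{g})=\chi(g)\,w\lambda_{\theta(g)}w^{-1},\quad g\in G,\]
where $\theta\colon G\to H/R(H)$ is onto. Since $H/R(H)$ is ICC, $\ker\theta$ contains $R(G)$. If $g\in\ker\theta$, then $\Phi(\lambda_{g}-\chi(g)1)\in\ker\pi_{H}$. By (\ref{kernels}), $\pi_{G}(\lambda_{g})$ is a scalar, so $g\in R(G)$. Therefore $\theta$ induces an isomorphism from $G/R(G)$ onto $H/R(H)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bergelson} V.~Bergelson, {\it Minimal idempotents and ergodic Ramsey theory}, in: Topics in Dynamics and Ergodic Theory, London Math. Soc. Lecture Note Ser. 310, Cambridge Univ. Press, 2003, 8--39.
\bibitem{Boedihardjo} M.~T.~Boedihardjo, {\it $C^{*}$-algebras isomorphically representable on $l^{p}$}, Anal. PDE {\bf 13} (2020), 2173--2181.
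\bibitem{CGT} Y.~Choi, E.~Gardella and H.~Thiel, {\it Rigidity results for $L^{p}$-operator algebras and applications}, Adv. Math. {\bf 452} (2024), 109747.
\bibitem{Clarkson} J.~A.~Clarkson, {\it Uniformly convex spaces}, Trans. Amer. Math. Soc. {\bf 40} (1936), 396--414.
\bibitem{Connes} A.~Connes, {\it Classification of injective factors}, Ann. of Math. (2) {\bf 104} (1976), 73--115.
\bibitem{GG} E.~Gardella and J.~Gundelach, {\it Embeddings of $L^{p}$-operator algebras}, preprint, 2026, arXiv:2601.15204.
\bibitem{GT} E.~Gardella and H.~Thiel, {\it Isomorphisms of algebras of convolution operators}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 55} (2022), 1433--1471.
\bibitem{HS} N.~Hindman and D.~Strauss, {\it Algebra in the Stone--\v{C}ech Compactification}, 2nd ed., de Gruyter, Berlin, 2012.
\bibitem{IPV} A.~Ioana, S.~Popa and S.~Vaes, {\it A class of superrigid group von Neumann algebras}, Ann. of Math. (2) {\bf 178} (2013), 231--286.
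\bibitem{KW} N.~J.~Kalton and G.~V.~Wood, {\it Homomorphisms of group algebras with norm less than $\sqrt{2}$}, Pacific J. Math. {\bf 62} (1976), 439--460.
\bibitem{KV} A.~S.~Krogager and S.~Vaes, {\it A class of $\mathrm{II}_{1}$ factors with exactly two group measure space decompositions}, J. Math. Pures Appl. (9) {\bf 108} (2017), 88--110.
\bibitem{Lamperti} J.~Lamperti, {\it On the isometries of certain function-spaces}, Pacific J. Math. {\bf 8} (1958), 459--466.
\bibitem{Lions} P.-L.~Lions, {\it The concentration-compactness principle in the calculus of variations. The locally compact case, part 1}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 1} (1984), 109--145.
\bibitem{vN} J.~von Neumann, {\it Almost periodic functions in a group. I}, Trans. Amer. Math. Soc. {\bf 36} (1934), 445--492.
\bibitem{Passman} D.~S.~Passman, {\it The Algebraic Structure of Group Rings}, Wiley, New York, 1977.
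\bibitem{Popa} S.~Popa, {\it Strong rigidity of $\mathrm{II}_{1}$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. {\bf 165} (2006), 369--408.
\bibitem{Wendel} J.~G.~Wendel, {\it Left centralizers and isomorphisms of group algebras}, Pacific J. Math. {\bf 2} (1952), 251--261.
\end{thebibliography}
\end{document}
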